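\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\BF{{\mathbb F}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\BQ{{\mathbb Q}}
\newcommand\BG{{\mathbb G}}
\newcommand\CO{{\mathcal O}}
\newcommand\CA{{\mathcal A}}
\newcommand\CS{{\mathcal S}}
\newcommand\CT{{\mathcal T}}
\newcommand\fg{{\mathfrak g}}
\newcommand\inv{^{-1}}
\newcommand\genby[1]{\langle#1\rangle}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\soc{soc}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\GU{GU}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\CSp{CSp}
\DeclareMathOperator\PCSp{PCSp}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\GO{O}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
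\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}

\title{Shintani descent and Morita equivalences for finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G(q)$ be a finite classical group and $\ell$ a prime not dividing $q$.
Shintani descent compares the characters of $G(q^r)$ with those of $G(q)$.
We lift it to modules and show that, for odd $q$ and suitable primes $r$, it
is induced on the unipotent $\ell$-blocks by a splendid Morita equivalence
(odd orthogonal groups are treated only for $\ell=2$). The defect groups are
arbitrary. With a theorem of Eteve, this shows that the unipotent blocks over
$\overline\BF_\ell$ depend, up to Morita equivalence, only on the closed
subgroup of $\BZ_\ell^\times$ generated by $q$. We obtain this in all
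classical types when $\ell$ is odd, and in types $A$, ${}^2A$, $B$ and $C$
when $\ell=2$.
\end{abstract}
\maketitle

\section{Shintani descent of modules}\label{sec descent}
Shintani descent identifies the class functions on the coset
$\mathbf G^{F^r}F$ with those on $\mathbf G^F$; see \cite[\S1]{DM}. When $r$
is prime to $|\mathbf G^F|$, every class of the coset meets $\mathbf G^FF$.
Up to a permutation of the classes of $\mathbf G^F$, the descent then consists
of restricting to $\mathbf G^F$ and taking the trace of $F$, which is
Glauberman's correspondence. This operation makes sense for modules, and we
begin by setting it up.

Let $\CO$ be a large enough complete discrete valuation ring of characteristic
$0$, with algebraically closed residue field $k$ of characteristic $\ell$.
Modules are finite-dimensional over $k$, or lattices over $\CO$. The Green
ring of a group is the complex vector space with basis the isomorphism classes
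of its indecomposable modules.

Let $r>\ell$ be a prime. Let a cyclic group $\genby\sigma$ of order $r$ act on
a finite group $\tilde H$ of order prime to $r$, and assume that
$H=\tilde H^\sigma$ has index prime to $\ell$. We write $\tilde H\genby\sigma$
for the semidirect product, and $\lambda$ will always be a character of
$\genby\sigma$.

A $\sigma$-stable irreducible character $\chi$ has a unique extension
$\hat\chi$ which is rational at $\sigma$. For $h\in H$ one has
$\hat\chi(h\sigma)=\pm\chi^\flat(h)$, where $\chi^\flat$ is irreducible
\cite[Ch.~13]{Is}. By Watanabe \cite{W}, all characters of a $\sigma$-stable
block are $\sigma$-stable, and $\chi\mapsto\pm\chi^\flat$ is a perfect
isometry onto a block of $H$. In particular $\chi(1)$ and $\chi^\flat(1)$ have
the same $\ell$-part.

Let $b$ be a sum of $\sigma$-stable block idempotents, and put
$B=b\CO\tilde H$. The class sum $\kappa$ of $\sigma$ is the sum of all
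elements of order $r$ in $\tilde H\sigma$. It acts in $\hat\chi\lambda$ by
$\lambda(\sigma)$ times an integer prime to $\ell$. As $r\nmid\ell-1$, the
$\hat\chi$ with $\chi$ in $b$ form a union of blocks, whose idempotent
$\hat b$ is the part of $b$ where $\kappa$ has eigenvalues in
$\BF_\ell^\times$. Multiplication by $\hat b$ identifies $B$ with
$\hat b\CO\tilde H\genby\sigma$. Thus a $B$-module $V$ has a \emph{canonical
extension} $\hat V$, whose Brauer character is rational at $\sigma$. For
$\zeta^r=1$ let $e_\zeta\in B^H$ be the idempotent onto the
$\zeta$-eigenspace of $\sigma$.

\begin{definition}
For a module $V$ of $H\times\genby\sigma$, with eigenspaces $V_\zeta$, we put
$\Sh V=\sum_\zeta\zeta[V_\zeta]$ in the Green ring of $H$. For a $B$-module we
put $\Sh V=\Sh\hat V$. Thus $\Sh V=\gamma\otimes_BV$, where $\gamma$ is the
virtual $(\CO H,B)$-bimodule
$$\gamma=\sum_\zeta\zeta\,[e_\zeta B].\qquad\text{We also put }
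\gamma^*=\sum_\zeta\zeta\inv[Be_\zeta].$$
\end{definition}
Bimodules of this kind have been considered by Okuyama and Tasaka; see
\cite{Ta}. The map $\Sh$ is multiplicative. It sends a permutation module
$\CO[X]$ to $\CO[X^\sigma]$, since the stabiliser in $H\times\genby\sigma$ of
a point not fixed by $\sigma$ lies in $H$.

\begin{proposition}\label{formal}
\begin{enumerate}
\item Let $V$ be an $\tilde H\genby\sigma$-module, $\tilde K$ a normal
$\sigma$-stable subgroup of $\tilde H$, and $K=\tilde K^\sigma$. Then
$\Sh(V^{\tilde K})=(\Sh V)^K$.
\item If $V$ is a $B$-module, then $\gamma^*\otimes_H\Sh V=[V]$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that the element $x=[\CO[\tilde H/H]]-[\CO]$ of the Green ring
of $\tilde H\genby\sigma$ is fixed by tensoring with any $\lambda$. A virtual
$\ell$-permutation module is determined by the Brauer characters of its Brauer
quotients. So it is enough to see that $\genby{Q,g}$ has exactly one fixed
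point on $\tilde H/H$ when $Q$ is an $\ell$-subgroup and $g\notin\tilde H$
normalises $Q$. After conjugation we may assume that $\sigma$ is a power of
$g$, so $g\in H\times\genby\sigma$. Then $Q$ lies in a $\sigma$-stable Sylow
subgroup. These are all $H$-conjugate, so $Q\subset H$. Since
$(\tilde H/H)^\sigma=\{H\}$, the claim follows.

For (1) we may assume $\tilde H=\tilde KH$. Then
$V^K\simeq(V\otimes\CO[\tilde H/H])^{\tilde K}$. The element
$(V\otimes x)^{\tilde K}$ is fixed by all $\lambda$, hence is killed by $\Sh$.

For (2), note that $Be_\zeta\otimes_HV_{\zeta'}$ is the $\hat b$-part of the
module induced from $V_{\zeta'}$, with $\sigma$ acting by $\zeta$. Grouping
the terms according to $\zeta/\zeta'$ gives
$$\gamma^*\otimes_H\Sh V=\sum_\lambda\lambda(\sigma)\inv\,
\hat b\bigl(\hat V\otimes\CO[\tilde H/H]\otimes\lambda\bigr).$$
Here $x$ contributes $0$ and the trivial module contributes $[V]$.
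\end{proof}

\section{A conjecture and two theorems}
Digne and Michel \cite{DM} ask whether the Shintani twisting preserves Lusztig
series and commutes with Jordan decomposition. These are questions about class
functions. For module categories, the natural question is whether the descent
from $G(q^r)$ to $G(q)$ comes from an equivalence. It is a case of the
following conjecture, which is the analogue for blocks of the theorem of Broto,
M{\o}ller and Oliver on fusion systems \cite{BMO}. See \cite[\S6.1]{R} for
Rouquier's discussion of the problem.

\begin{conjecture}\label{conj}
Let $\BG$ be a generic finite reductive group. If two prime powers $q$ and
$q'$ generate the same closed subgroup of $\BZ_\ell^\times$, then the sums of
the unipotent blocks of $\overline\BF_\ell\BG(q)$ and
$\overline\BF_\ell\BG(q')$ are Morita equivalent.
\end{conjecture}

For odd $\ell$ the hypothesis says that $q$ and $q'$ have the same order $d$
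modulo $\ell$, and that $q^d-1$ and $q'^d-1$ have the same $\ell$-part. For
$\ell=2$ it says that $q\equiv q'\pmod4$, and that $q^2-1$ and $q'^2-1$ have
the same $2$-part.

Such equivalences have been built for some small defect groups, for instance
in \cite{KK,KL}. For $\GL_n$, Kessar \cite{Ke} showed that Shintani descent
gives perfect isometries. Watanabe's isometries come from Morita equivalences
in $\ell$-solvable groups \cite{HL}. The recent proof of Donovan's conjecture
\cite{OA} bounds the number of Morita classes, without saying which values of
$q$ give the same class. The closest result is Eteve's.

\begin{theorem}[Eteve \cite{E}]\label{eteve}
Let $\BG$ have connected centre and not be of Suzuki or Ree type. For every
prime power $q$ prime to $\ell$ there is $n_q$ such that, if
$q'\equiv q\pmod{\ell^{n_q}}$, the categories of unipotent representations of
$\BG(q)$ and $\BG(q')$ over $\BF_\ell$ are equivalent.
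\end{theorem}

This is a continuity statement, whereas Conjecture \ref{conj} also compares
values of $q$ which need not be congruent modulo $\ell$. We prove the
following two results. A Morita equivalence is called \emph{splendid} if it is
given by an $\ell$-permutation bimodule with diagonal vertices. The unipotent
blocks of an orthogonal group are those covering unipotent blocks of $\SO$.

\begin{theorem}\label{main}
Let $q$ be odd and prime to $\ell$. Let $G$ be $\GL_n$, $\GU_n$, $\Sp_{2n}$ or
$\GO^\pm_{2n}$; if $\ell=2$ we also allow $\GO_{2n+1}$. Let $r>\ell$ be a
prime such that the order of $q$ modulo $r$ is odd and larger than $2n+1$.
Let $b$ be the sum of the unipotent blocks of $G(q^r)$ and $\sigma$ the
Frobenius automorphism over $\BF_q$.

Then $\gamma$ is the class of a bimodule, which induces a splendid Morita
equivalence between the unipotent blocks of $\CO G(q^r)$ and of $\CO G(q)$.
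In particular $\Sh$ maps simple modules to simple modules and preserves
decomposition numbers.
\end{theorem}

\begin{theorem}\label{closure}
Conjecture \ref{conj} holds for every $\ell$ when $\BG$ is $\GL_n$, $\GU_n$,
$\SO_{2n+1}$ or $\PCSp_{2n}$. For odd $\ell$ it holds for every simple group
of type $B_n$, $C_n$, $D_n$ or ${}^2D_n$.
\end{theorem}

In Theorem \ref{closure} the prime powers $q$ and $q'$ may be even, and may be
powers of different primes. We do not prove the conjecture for exceptional
groups, nor for the connected groups of type $D$ when $\ell=2$.

\section{When the descent is an equivalence}
We keep the notation of Section \ref{sec descent}. Let $R$ be an
$\ell$-subgroup of $H$ and $S$ a simple $kC_{\tilde H}(R)\Br_R(b)$-module. Let
$N_S$ be its stabiliser in $N_H(R)$. By Clifford theory, $S$ extends to a
module $S^+$ for a central extension $\tilde L$ of $C_{\tilde H}(R)N_S/R$.
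This extension is pulled back from $N_S/RC_H(R)$, and its kernel has order
prime to $\ell r$. The group $\genby\sigma$ acts on $\tilde L$, and
$L=\tilde L^\sigma$ is the corresponding extension of $N_S/R$.

The image of $\kappa$ under $\Br_R$ is the class sum of $\sigma$ in
$C_{\tilde H}(R)\genby\sigma$. Hence $S$ is $\sigma$-stable, and
$\Br_R(e_\zeta)$ acts on $S$ as the projector onto the $\zeta$-eigenspace of
the canonical extension $\hat S$. The module $S^+$ is $\sigma$-stable too.

\begin{proposition}\label{local}
Assume that $\Sh S^+$ is the class of a non-zero $kL$-module for all $(R,S)$
with $R\ne1$. Then $\gamma=[M]+\Delta$, where $M$ is a bimodule without
projective summands, projective on each side, and $\Delta$ is a complex linear
combination of projective bimodules.

If the assumption also holds for $R=1$, then $\gamma$ is the class of a
bimodule which induces a splendid Morita equivalence between $B$ and a sum of
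blocks of $\CO H$.
\end{proposition}
\begin{proof}
The action of $\sigma$ on $\hat S$ commutes with $L$, by uniqueness of the
canonical extension. So it differs from the canonical action on $S^+$ by a
factor $\lambda(\sigma)$. The Brauer characters of both are rational at
$\sigma$, and the second has the non-zero value $\dim\Sh S^+$. As $r$ is odd,
$\lambda=1$.

The endomorphism ring of the $(\CO H,B)$-bimodule $B$ is $B^H$. The
indecomposable summands of $B$ thus correspond to the points $\alpha$ of
$B^H$. Let $R_\delta$ be a defect pointed group of $\alpha$; we have $R=1$
exactly when the summand is projective. The local point $\delta$ corresponds
to a simple module $S$ as above, and its multiplicity module is $S^+|_L$.

By the Puig correspondence and the Burry--Carlson--Puig theorem
\cite[\S\S19--20]{Th}, $\alpha$ corresponds to an indecomposable projective
$kL$-module $P_\alpha$. For any idempotent $e\in B^H$, the multiplicity of
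$\alpha$ in $e$ is that of $P_\alpha$ as a summand of $\Br_R(e)S^+$. Taking
$e=e_\zeta$, we find that the coefficient of $\alpha$ in $\gamma$ is the
coefficient of $P_\alpha$ in $\Sh S^+$. Under our assumption it is a
non-negative integer. This proves the first assertion, and shows that under
the second assumption $\gamma$ is the class of a bimodule.

That bimodule is a sum of summands of the permutation module $\CO\tilde H$,
whose point stabiliser is the diagonal copy of $H$. It is projective on each
side, and its character $\sum_\chi\pm\chi^\flat\otimes\bar\chi$ must have all
signs positive. By Brou\'e's theorem \cite[Th\'eor\`eme 0.2]{Br} it induces a
Morita equivalence.
\end{proof}

It remains to find a way of removing $\Delta$.

\begin{definition}\label{triangular}
A \emph{triangular system} for $B$ consists of an ordering $S_1,\dots,S_m$ of
the simple $B$-modules, distinct simple $kH$-modules $S'_1,\dots,S'_m$,
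modules $\tilde Y_i$ for $k\tilde H\genby\sigma$ and modules $Y_i$ for $kH$,
such that
\begin{enumerate}
\item $\Sh\tilde Y_i=[Y_i]$ in the Green ring;
\item $S_i$ occurs once in $\tilde Y_i$, whose other composition factors over
$\tilde H$ are $S_j$ with $j<i$;
\item $S'_i$ occurs once in $Y_i$, whose other composition factors are $S'_j$
with $j<i$.
\end{enumerate}
\end{definition}

The next proof is a variant of the ``stripping-off'' method used, together
with Linckelmann's theorem \cite{Li}, in papers such as \cite{KK,KL}.

\begin{proposition}\label{strip}
Assume that $\gamma=[M]+\Delta$ as in Proposition \ref{local}, and that $B$
has a triangular system. Then $\Sh S_i=[S'_i]$ for all $i$.
\end{proposition}
\begin{proof}
We work over $k$ and write $P_T$ for the projective cover of $T$. Since $M$
has no projective summand, $\soc(kH)\,M\soc(B)=0$. As $M$ is projective over
$B$, it follows that $M\otimes S$ has no projective summand when $S$ is
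simple. The same holds for the dual $M^*$, which gives both adjoints of
$M\otimes-$. Write $\Delta=\sum c_{T,S}[P_T\otimes P_S^*]$, so that
$$\Delta\otimes S=\sum_Tc_{T,S}[P_T],\qquad
\Delta^*\otimes T=\sum_S\bar c_{T,S}[P_S].$$

We use induction on $i$. Let $\Sigma=\{S'_j\}_{j<i}$. Let $\CS$ be the span of
the indecomposable modules whose composition factors all lie in $\Sigma$. For
$j<i$ we have $\gamma\otimes S_j=[S'_j]$, hence $\gamma^*\otimes S'_j=[S_j]$
by Proposition \ref{formal}(2). So $S_j$ is projective if and only if $S'_j$
is. Separating projective from non-projective terms in these two identities, we
get for $j<i$:
\begin{itemize}
\item[(a)] if $S_j$ is not projective, then $M\otimes S_j\simeq S'_j$ and
$\Delta\otimes S_j=0$;
\item[(b)] $M^*\otimes S'_j$ is $S_j$ or $0$, so $M\otimes S_i$ has no
submodule or quotient in $\Sigma$;
\item[(c)] $c_{S'_j,S_i}=0$.
\end{itemize}
Projective simple modules split off any module. So by (a), $\gamma$ sends into
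$\CS$ every module whose factors are $S_j$ with $j<i$.

Now $\tilde Y_i$ is a sum of modules $\hat V\otimes\lambda$. Let $X$ be the
indecomposable $k\tilde H$-summand of $\tilde Y_i$ involving $S_i$, and $X'$
the indecomposable summand of $Y_i$ involving $S'_i$. Condition (1) gives
\begin{equation}\label{cong}
\gamma\otimes X\equiv c\,[X']\pmod\CS
\end{equation}
for some $r$-th root of unity $c$.

If $S_i$ is projective then $X=S_i$. By Watanabe's theorem $\gamma\otimes S_i$
is then, up to sign, a projective simple module. Thus $X'=S'_i$, the sign is
$c$, and $c=1$ as $r$ is odd.

Suppose that $S_i$ is not projective. Then $X$ has no projective composition
factor. By (a) there are submodules $N_1\subset N_2\subset M\otimes X$ with
$N_2/N_1\simeq M\otimes S_i$, such that $N_1$ and $(M\otimes X)/N_2$ have all
their factors in $\Sigma$. A summand $P_T$ of $M\otimes X$ with
$T\notin\Sigma$ would lie in $N_2$ and meet $N_1$ trivially. It would then be
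a summand of $M\otimes S_i$, which is impossible. On the other hand (a), (c)
and (\ref{cong}) give
$$[M\otimes X]\equiv c\,[X']-\sum_{T\notin\Sigma}c_{T,S_i}[P_T]\pmod\CS.$$

If $X'$ were one of these $P_T$, all factors of $M\otimes X$ would lie in
$\Sigma$, so $M\otimes S_i=0$ by (b). Then $\gamma\otimes S_i$ would be a
combination of projective modules, and so would
$[S_i]=\gamma^*\otimes\gamma\otimes S_i$, a contradiction. Hence all
$c_{T,S_i}$ vanish and $c=1$. Therefore $M\otimes S_i$ has the factor $S'_i$
once, and its other factors lie in $\Sigma$. By (b) it is $S'_i$.
\end{proof}

\section{The case of a classical group}
Let $q$, $r$ and $G=G(q)$ be as in Theorem \ref{main}. We view $G$ as the
isometry group of a space $V$ with a Hermitian or skew-Hermitian form over
$\BF_q$, $\BF_{q^2}$ or $\BF_q\times\BF_q$, the last case giving $\GL_n$. Let
$\CA$ be the endomorphism algebra of $V$, with its involution. A tilde denotes
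extension of scalars to $\BF_{q^r}$.

The prime $r$ does not divide the order of $\GL_{\BF_q}(V)$, hence divides the
order of none of the groups below. It is odd and prime to $\ell(\ell-1)$, so
each $(q^{jr}\pm1)/(q^j\pm1)$ is prime to $\ell$. Thus Section
\ref{sec descent} applies to all these groups.

Put $\Gamma=G$, except that $\Gamma=\CSp_{2n}(q)$ if $\ell=2$ and $G$ is
symplectic. For an $\ell$-subgroup $R$ of $\Gamma$, the algebra $\CA^R$ is
semisimple. So $C_G(R)$, which is its unitary group, is a product of linear,
unitary, symplectic and orthogonal groups over extensions of $\BF_q$. We write
$C_G(R)=C_0\times C_+$, where $C_0$ is the isometry group of $V^R$ if $\ell$
is odd and $G$ is symplectic or orthogonal, and $C_0=1$ otherwise. For odd
$\ell$, the factors of $C_+$ are linear or unitary, and $C_0$ is symplectic or
even orthogonal, because a group of odd order has no non-trivial real
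irreducible character. Let $b_R$ be the sum of the unipotent blocks of
$C_{\tilde G}(R)$.

\begin{lemma}\label{brauer}
If $R\subset R'$ are $\ell$-subgroups of $\Gamma$, with $R$ normal in $R'$,
then $\Br_{R'}(b_R)=b_{R'}$.
\end{lemma}
\begin{proof}
By transitivity it is enough to show that $\Br_R(b_1)=b_R$. For $\ell=2$, each
$b_R$ is the principal block \cite[Theorem 21.14]{CE}, and we apply Brauer's
third main theorem.

For odd $\ell$, take $1\ne x\in Z(R)$. By \cite[Th\'eor\`eme 3.2]{BM} we have
$\Br_{\genby x}(b_1)=b_{\genby x}$. The centraliser of $x$ is the isometry
group of $\tilde V^x$ times a product of linear and unitary groups. Each of
the latter has a centre of order divisible by $\ell$, so its only unipotent
block is the principal one \cite{FS}. The same holds for the centralisers of
$R$ in them. We conclude by the third main theorem for these factors, and by
induction on the dimension for $\tilde V^x$.
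\end{proof}

The induction will run over the following groups.
\begin{definition}
A \emph{local group} is a finite group $H$ of order prime to $r$, together
with a homomorphism $\pi:H\to\Gamma$, a normal $\ell$-subgroup $Z$, and a
normal subgroup $C$ which $\pi$ maps isomorphically onto $C_G(\pi Z)$. We put
$\tilde C=C_{\tilde G}(\pi Z)$, and let $\tilde H=\tilde CH$ be the quotient of
$\tilde C\rtimes H$ which identifies the two copies of $C$. We let $B_H$ be
the sum of the blocks of $\CO[\tilde H/Z]$ lying over $b_{\pi Z}$.
\end{definition}
We shall build a triangular system for $B_H$ out of Weil representations.

\vskip 6mm
\subsection*{\hfill$\Sh$ on Weil representations\hfill}
\hfill\break

Fix a non-trivial additive character of $\BF_q$. For a symplectic
$\BF_q$-space $W$, let $\omega_W$ be the Weil representation, realised over
$\CO$ in a Schr\"odinger model \cite{Ge}. We view
$\tilde W=W\otimes\BF_{q^r}$ as an $\BF_q$-space, with the form obtained by
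applying $r\inv\Tr_{\BF_{q^r}/\BF_q}$. Then $\sigma\in\Sp(\tilde W)$. For
characters, the following goes back to \cite{HW}.

\begin{proposition}\label{weil}
We have $\Sh\omega_{\tilde W}=[\omega_W]$ in the Green ring of $\Sp(W)$, on
restriction to any subgroup of order prime to $r$.
\end{proposition}
\begin{proof}
As $q$ has odd order modulo $r$, no non-trivial simple
$\BF_q\genby\sigma$-module is self-dual. Hence
$\BF_{q^r}=\BF_q\perp(X\oplus X')$, with $X$ and $X'$ stable under $\sigma$
and totally isotropic for the trace form. Therefore
$\omega_{\tilde W}\simeq\omega_W\otimes\CO[W\otimes X]$. The usual twist by
the quadratic character of the determinant on $W\otimes X$ is trivial, since
$\Sp(W)$ has determinant $1$ and $\sigma$ has odd order. Finally $\sigma$
fixes only $0$ in $W\otimes X$.
\end{proof}

We shall use two character formulas \cite{GH}. If $g-1$ is invertible, the
trace of $g$ on $\omega_W$ is a sign depending only on $\det(g-1)$. If $X$ is
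nilpotent and $c(X)=(1+X)(1-X)\inv$, the trace of $c(X)$ is
\begin{equation}\label{gauss}
|W|^{-1/2}\sum_{w\in W}\psi\langle Xw,w\rangle
\end{equation}
for a fixed non-trivial additive character $\psi$.

We also use the compatibility of the theta correspondence with Lusztig series
\cite{AMR,P2}. For linear and unitary pairs it preserves unipotent characters,
once $\omega_W$ is twisted by the quadratic character of the determinant on
$W$. For symplectic and orthogonal pairs it preserves the union of the series
whose parameter $s$ satisfies $s^2=1$.

\vskip 6mm
\subsection*{\hfill Modules attached to nilpotent elements\hfill}
\hfill\break

Let $H$ be a local group. Write $C_+$ as the isometry group of a space $V_0$
over a product $D$ of fields, in such a way that $\End_D(V_0)$ is the
corresponding factor of $\CA^{\pi Z}$. Let $e$ be a nilpotent element of the
Lie algebra of $C_+$.

Following Kraft and Procesi \cite{KP}, we give $V_i=e^iV_0$ the non-degenerate
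form $\langle e^ix,e^iy\rangle=\langle x,e^iy\rangle$. Let $K$ be the product
of the isometry groups of the $V_i$ for $i\ge1$. The group $C_+\times K$ acts
on
$$W=\bigoplus_{i\ge0}\Hom_D(V_i,V_{i+1}),$$
preserving the symplectic form $\Tr(T^*T')$, where the trace is taken down to
$\BF_q$. Let $\varepsilon$ be the product of the quadratic twisting characters
of the linear and unitary pairs occurring in $W$. We put
$$Y_e=(\omega_W\otimes\varepsilon)^K.$$
This is an iterated theta lift of the trivial character. It lies in the
unipotent blocks of $C_+$, since symplectic and orthogonal factors occur in
$C_+$ only when $\ell=2$.

An element of the stabiliser $H_e$ acts on $\End_D(V_0)$ through a semilinear
similitude of $V_0$, unique up to a scalar. It induces similitudes of all the
$V_i$ with the same multiplier, and hence a well-defined element of $\Sp(W)$.
Extending $\varepsilon$ trivially on $H_e$, we make $Y_e$ a module for
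$C_+\rtimes H_e$. An element $x\in C_+\cap H_e$ acts on $W$ as
$(x,x|_{V_1},\dots)\in C_+\times K$. So the kernel of $C_+\rtimes H_e\to H$
acts on $Y_e$ by a sign character.

The same construction over $\BF_{q^r}$ gives $\tilde Y_e$, with the same sign
character. Propositions \ref{weil} and \ref{formal}(1) show that
\begin{equation}\label{ShYe}
\Sh\tilde Y_e=[Y_e]\quad\text{in the Green ring of }C_+\rtimes H_e.
\end{equation}
As $r$ is odd, extension of scalars is a bijection from the nilpotent orbits
of $C_+$ to those of $\tilde C_+$. Put $\nu(e)=\sum_iN^{-i}\dim_{\BF_q}V_i$,
for a fixed large integer $N$.

\begin{proposition}\label{nilpotent}
The simple modules in the unipotent blocks of $C_+$ can be labelled $S_e$ by
the nilpotent orbits, $H$-equivariantly, so that $S_e$ occurs once in the
reduction of $Y_e$, and the other composition factors are $S_{e'}$ with
$\nu(e')<\nu(e)$. The same holds for $\tilde C_+$.
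\end{proposition}
\begin{proof}
We may treat one factor of $C_+$ at a time; call it $J$, with Lie algebra
$\fg$. Choose a Dynkin grading $V_0=\bigoplus V_0^j$ for which $e$ has degree
$-2$. It induces a grading $\fg^j$, and we let $U^{\ge j}=c(\fg^{\ge j})$ for
$j\geq1$. The map $\psi_e:c(X)\mapsto\psi\Tr(Xe)$ is a character of
$U^{\ge2}$. Kawanaka's generalised Gelfand--Graev character
$$\Gamma_e=|\fg^1|^{-1/2}\Ind_{U^{\ge2}}^J\psi_e$$
is induced from an irreducible character of $U^{\ge1}$, so it is the character
of a projective module. The first of the next two lemmas is a finite-field
version of a special case of a theorem of Gomez and Zhu \cite{GZ}.

\begin{lemma}\label{whittaker}
Let $V'$ carry a form of the sign opposite to that of $V_0$, with isometry
group $J'$. Let $\omega$ be the Weil representation of $W=\Hom_D(V_0,V')$, and
assume that $\dim V'\le\rank e$. Then $\Hom_J(\Gamma_e,\omega)=0$ unless $V'$
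is isometric to $eV_0$. In that case its character is $\overline{\Gamma_{e_1}}$,
where $e_1=e|_{eV_0}$.
\end{lemma}
\begin{proof}
Let $\fg'$ be the Lie algebra of $J'$, and let $X\in\fg$ and $X'\in\fg'$ be
nilpotent. They act on $W$ by commuting skew-adjoint operators $u$ and $v$,
and $c(u)c(v)=c\bigl((u+v)(1+uv)\inv\bigr)$. The unipotent operator $1+uv$ has
a self-adjoint square root commuting with $u$ and $v$. After a change of
variable, and a suitable normalisation of $\psi$, (\ref{gauss}) shows that the
trace of $(c(X),c(X'))$ is
$$|W|^{-1/2}\sum_{T\in W}\psi\bigl(\Tr(XT^*T)-\Tr(X'TT^*)\bigr).$$
Hence the trace of $c(X')$ on $\Hom_J(\Gamma_e,\omega)$ is
\begin{equation}\label{slice}
|\fg^1|^{-1/2}|W|^{-1/2}\sum_{T^*T\in e+\fg^{\ge-1}}\psi(-\Tr(X'TT^*)).
\end{equation}

Let $T$ occur in this sum. With respect to the filtration $V_0^{\ge j}$, the
graded map of $T^*T$ is $e$. So $T^*T$ has rank at least that of $e$. This
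forces $\dim V'=\rank e$, the map $T$ to be onto, and the graded space of
$\ker T$ to be $\ker e$. The subspaces $T(V_0^{\ge j+1})$ then form a self-dual
filtration of $V'$, whose graded space is identified isometrically with
$eV_0$. Such a filtration can be split compatibly with the form, so
$V'\simeq eV_0$. Otherwise the sum is empty, and taking $X'=0$ proves the
vanishing assertion.

Now let $V'=eV_0$, with the grading $V'^j=eV_0^{j+1}$, which is a Dynkin
grading for $e_1$. Let $\tau\in W^{-1}$ be the map $e:V_0\to V'$, and put
$\CT=\tau+W^{\ge0}$. By what precedes, the index set of (\ref{slice}) is
$J'\times^{U'^{\ge1}}\CT$.

The map $T\mapsto TT^*$ sends $\CT$ to $e_1+\fg'^{\ge-1}$. The component of
degree $j-1$ of $TT^*$ is $T_j\tau^*+\tau T_j^*$, plus terms involving only
components of $T$ of lower degree. As $\tau^*$ is injective, this linear map
$W^j\to\fg'^{j-1}$ is onto. So all fibres of $\CT\to e_1+\fg'^{\ge-1}$ have
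the same size. Summing over $e_1+\fg'^{\ge-1}$, we find that (\ref{slice})
equals
$$\bigl(|W^0|\big/|\fg^1||\fg'^1|\bigr)^{1/2}\;
\overline{\Gamma_{e_1}}(c(X')).$$
Put $a_j=\dim_DV_0^j$, so that $\dim_DV'^j=a_{|j|+1}$. Up to the common factor
$[D:\BF_q]$, the dimensions of $W^0$, $\fg^1$ and $\fg'^1$ are
$$a_0a_1+2\sum_{j\ge1}a_ja_{j+1},\qquad\sum_{j\ge0}a_ja_{j+1},\qquad
\sum_{j\ge1}a_ja_{j+1}.$$
The constant is therefore $1$.

Finally let $g'\in J'$ have semisimple part $s\ne1$. Split $V'$ into $V'^s$
and its orthogonal. For $g\in U^{\ge2}$, the second summand contributes to the
trace of $(g,g')$ a sign independent of $g$. So the trace of $g'$ on
$\Hom_J(\Gamma_e,\omega)$ is, up to sign, a trace on the analogous space for
$V'^s$. That space is zero, as $\dim V'^s<\rank e$.
\end{proof}

\begin{lemma}\label{count}
The number of simple modules in the unipotent blocks of $J$ is at most the
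number of unipotent classes of $J$.
\end{lemma}
\begin{proof}
We show that a linear combination $\chi$ of characters of these blocks is
determined on $\ell'$-elements by its values on unipotent elements. Let $su$
be the Jordan decomposition of an $\ell'$-element. Either $J$ is linear or
unitary, or $s$ has odd order. In both cases $su$ lies in the identity
component, where the connected centraliser of $s$ is a Levi subgroup $L$.

The character formula \cite[Ch.~10]{book} gives $\chi(su)={}^*\!R_L\chi(su)$.
The constituents of ${}^*\!R_L\chi$ lie in series labelled by
$\ell$-elements, so the central $\ell'$-element $s$ acts trivially in them.
Thus $\chi(su)={}^*\!R_L\chi(u)$. By the same formula, this depends only on
the values of $\chi$ on unipotent elements.
\end{proof}

We return to the proposition. Up to a linear character trivial on unipotent
elements, $Y_e$ is $(\omega\otimes Y_{e_1})^{J'}$, where $V'=eV_0$. We apply
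Lemma \ref{whittaker} to another nilpotent element $e'$. It shows that
$\langle\Gamma_{e'},Y_e\rangle=0$ if $\rank e'>\rank e$. If the ranks are
equal, the scalar product is zero unless $e'V_0\simeq eV_0$, and then it is
$\langle\Gamma_{e'_1},Y_{e_1}\rangle$. By Witt's theorem, the orbit of $e$ is
determined by the isometry class of $(eV_0,e_1)$. By induction we get
$\langle\Gamma_e,Y_e\rangle=1$, and $\langle\Gamma_{e'},Y_e\rangle\ne0$ only
if $e'$ is conjugate to $e$ or $\nu(e')<\nu(e)$.

Since $\Gamma_e$ is projective, exactly one composition factor $S_e$ of the
reduction of $Y_e$ pairs non-trivially with it, and this factor occurs once.
By triangularity the $S_e$ are distinct. By Lemma \ref{count} and the
bijection $c$, they are all the simple modules. Any other factor $S_{e'}$ of
$Y_e$ pairs non-trivially with $\Gamma_{e'}$, so $\nu(e')<\nu(e)$. The
construction is clearly equivariant.
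\end{proof}

\vskip 6mm
\subsection*{\hfill Modules attached to symbols\hfill}
\hfill\break

We turn to $C_0$, so $\ell$ is odd. The unipotent characters $\rho_\Lambda$ of
a symplectic or even orthogonal group are labelled by symbols $\Lambda$ with
ordered rows. The defect is congruent modulo $4$ to $1$ for $\Sp$, to $0$ for
$\GO^+$ and to $2$ for $\GO^-$. In the orthogonal case, exchanging the rows
tensors with $\det$. If $z_1\ge z_2\ge\cdots$ are the entries of $\Lambda$,
its rank is $\sum z_i$ and its $a$-value is $\sum(i-1)z_i$, each up to a
constant depending only on the number of entries \cite[Ch.~4]{Lu}.

We need two known results. The first is the unitriangularity theorem of
Brunat, Dudas and Taylor \cite{BDT}. The simple modules in the unipotent
blocks can be labelled $S_\Lambda$ so that the reduction of $\rho_\Lambda$
contains $S_\Lambda$ once, and otherwise only $S_{\Lambda'}$ with
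$a(\Lambda')<a(\Lambda)$. It passes from $\SO$ to $\GO$ by Clifford theory, as
$\ell$ is odd.

The second is the description of the theta correspondence conjectured in
\cite{AMR} and proved by Pan \cite{P1}. Let $(J,J')$ be a pair consisting of a
symplectic and an even orthogonal group, in either order. Normalise the Weil
representation $\omega$ so that the orthogonal group acts by permutations in
its Schr\"odinger model. Call \emph{distinguished} the upper row of the
symbols of $J$ if the orthogonal group is of type $+$, and the lower row
otherwise. Then the lift of a unipotent character $\rho_\Theta$ of $J'$ is a
multiplicity-free sum of unipotent characters. It contains $\rho_\Lambda$ if
and only if, after a shift, $\Lambda$ has distinguished row $(x_0,\dots,x_u)$
and other row $(y_1,\dots,y_v)$, and $\Theta$ has rows $(x'_1,\dots,x'_u)$ and
$(y'_1,\dots,y'_v)$ in the opposite positions, with
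$$x_0>x'_1\ge x_1>\dots>x'_u\ge x_u,\qquad
y'_1\ge y_1>\dots>y'_v\ge y_v.$$

\begin{proposition}\label{symbols}
For each symbol $\Lambda$ of $C_0$ there are lattices $\tilde Y_\Lambda$ for
$\tilde C_0\genby\sigma$ and $Y_\Lambda$ for $C_0$ such that
$\Sh\tilde Y_\Lambda=[Y_\Lambda]$. The reduction of each contains $S_\Lambda$
once, and otherwise only $S_{\Lambda'}$ with $a(\Lambda')<a(\Lambda)$.
\end{proposition}
\begin{proof}
We use induction on the number of entries, starting from the trivial group.
Let $x$ be the largest entry of $\Lambda$. We can arrange that $x$ lies in the
distinguished row: by the choice of the type of $J'$ if $J=C_0$ is symplectic,
and by tensoring with $\det$ if it is orthogonal. Remove $x$ and exchange the
rows. This gives a symbol $\Theta$ of a group $J'$ whose rank is at most that
of $J$. Put $Y_\Lambda=(\omega\otimes Y_\Theta)^{J'}$, and define
$\tilde Y_\Lambda$ in the same way. Then
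$\Sh\tilde Y_\Lambda=[Y_\Lambda]$ by Propositions \ref{weil} and
\ref{formal}(1).

We claim that $\rho_\Lambda$ occurs once in $Y_\Lambda$, and that the other
constituents are $\rho_{\Lambda'}$, with rows of the same lengths, whose
entries strictly dominate those of $\Lambda$. This implies
$a(\Lambda')<a(\Lambda)$, hence the proposition.

Let $\Lambda'$ occur in the lift of a constituent $\Theta'$ of $Y_\Theta$. By
induction the entries of $\Theta'$ dominate those of $\Theta$. The entries of
$\Lambda'$ are obtained from those of $\Theta'$ by lowering some of them, and
adjoining an entry $x'$ equal to $x$ plus the total amount of lowering. So the
sum of the $j$ largest entries of $\Lambda'$ is at least $x$ plus the sum of
the $j-1$ largest entries of $\Theta'$. This in turn is at least the sum of
the $j$ largest entries of $\Lambda$.

If equality holds for all $j$, then $x'=x$, nothing was lowered, and $\Theta'$
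has the same entries as $\Theta$. By induction $\Theta'=\Theta$, whence
$\Lambda'=\Lambda$. Conversely $\rho_\Lambda$ occurs once in the lift of
$\rho_\Theta$. This proves the claim.
\end{proof}

\vskip 6mm
\subsection*{\hfill$\Sh$ on local groups\hfill}
\hfill\break

\begin{proposition}\label{system}
For every local group $H$, the blocks of $B_H$ are $\sigma$-stable and $B_H$
has a triangular system. The $S'_i$ are all the simple $k[H/Z]$-modules lying
over unipotent blocks of $C$.
\end{proposition}
\begin{proof}
When $C_0\ne1$, the action on $V^{\pi Z}$ gives a homomorphism $H\to C_0$. It
is the identity on $C_0$ and is trivial on $C_+$ and $Z$. Through it we view
$Y_\Lambda$ as an $H$-module.

By Propositions \ref{nilpotent} and \ref{symbols}, the simple modules in the
unipotent blocks of $C$ are the $S_e\otimes S_\Lambda$. The stabiliser of such
a module in $H$ is $C_+H_e$. As it occurs once in $Y_e\otimes Y_\Lambda$, it
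extends to a composition factor of this $C_+\rtimes H_e$-module.

Let $U$ run over the simple $k[H_e/C_0]$-modules on which $C_+\cap H_e$ acts
by the sign character found above. Then $Y_e\otimes Y_\Lambda\otimes U$
descends to $C_+H_e$, and $Z$ acts trivially on it. By Clifford theory, the
simple $H$-modules over $S_e\otimes S_\Lambda$ are the
$\Ind_{C_+H_e}^H(S_e\otimes S_\Lambda\otimes U)$, without repetition. Such a
module occurs once in
$$\Ind_{C_+H_e}^H(Y_e\otimes Y_\Lambda\otimes U),$$
and the other factors have a smaller value of $\nu(e)+a(\Lambda)$.

The same holds for $\tilde H$, with the same triples $(e,\Lambda,U)$ and with
$\sigma$ acting trivially on $U$. The inducing subgroup $\tilde CH_e$ has the
same coset representatives as $C_+H_e$, so $\Sh$ commutes with this induction.
Condition (1) of Definition \ref{triangular} now follows from (\ref{ShYe}) and
Proposition \ref{symbols}. We order the triples by $\nu(e)+a(\Lambda)$.
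Finally each simple $B_H$-module is the unique top-ranking factor of a
$\sigma$-stable module, so it is $\sigma$-stable.
\end{proof}

Theorem \ref{main} is the case $H=G$, $Z=1$ of the following.

\begin{theorem}\label{all local}
For every local group $H$, the descent from $\tilde H/Z$ to $H/Z$ maps simple
$B_H$-modules to simple modules. It is induced by a splendid Morita
equivalence between $B_H$ and the sum of the blocks of $\CO[H/Z]$ lying over
unipotent blocks of $C$.
\end{theorem}
\begin{proof}
We use induction on the $\ell$-part of $|H/Z|$. Let $R/Z$ be a non-trivial
$\ell$-subgroup of $H/Z$. Take $S$, $N_S$, $\tilde L$ and $S^+$ as before
Proposition \ref{local}, for the group $\tilde H/Z$.

Since $\sigma$ centralises $R$, we have
$[N_{\tilde H}(R),\sigma]\subset C_{\tilde C}(R)$. By coprime action,
$N_{\tilde H}(R)=C_{\tilde C}(R)N_H(R)$. Let $H_1$ be the central extension of
the preimage of $N_S$ in $H$ such that $H_1/R=L$. It contains $R$ and $C_C(R)$
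as normal subgroups, and with these it is a local group. Moreover
$\tilde H_1/R=\tilde L$.

The idempotent $b_{\pi Z}$ is supported on $\ell'$-elements of $\tilde C$.
Such an element centralises $Z$, so it centralises $R$ as soon as it
centralises $R/Z$. By Lemma \ref{brauer}, it follows that $S^+$ is a simple
$B_{H_1}$-module. As $|H_1/R|$ has a smaller $\ell$-part than $|H/Z|$, the
element $\Sh S^+$ is the class of a simple module.

Proposition \ref{local} now gives $\gamma=[M]+\Delta$. By Propositions
\ref{system} and \ref{strip}, $\Sh S_i=[S'_i]$ for all $i$. This is the
assumption of Proposition \ref{local} for the trivial subgroup, and the second
part of that proposition concludes the proof.
\end{proof}

\section{Changing $q$}
We prove Theorem \ref{closure}. We first check that, for $q$ and $r$ as in
Theorem \ref{main}, the unipotent blocks of $\BG(q^r)$ and $\BG(q)$ are Morita
equivalent when $\BG$ has connected centre. For $\GL_n$ and $\GU_n$ this is
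Theorem \ref{main}.

Let $\ell=2$. For $\SO_{2n+1}$ we apply Theorem \ref{all local} to
$H=\GO_{2n+1}(q)$ and $Z=\{\pm1\}$. For $\PCSp_{2n}$ we apply it to
$H=\CSp_{2n}(q)$, with $Z$ the Sylow $2$-subgroup of the centre. Then
$\tilde H/Z$ and $H/Z$ are central extensions of $\PCSp_{2n}(q^r)$ and
$\PCSp_{2n}(q)$ by groups of odd order, so they have the same principal blocks
as these groups.

Let $\ell$ be odd. In types $B$, $C$ and $D$ the unipotent blocks do not
depend on the isogeny type \cite[Ch.~17]{CE}, so type $C$ is covered by
Theorem \ref{main}.

For type $D$, let $M$ be the bimodule of Theorem \ref{main} for
$\GO^\pm_{2n}$. Its class $\gamma$ is fixed by tensoring with
$\det\otimes\det$, and $M$ is multiplicity-free. So $M$ is induced from a
module $M_0$ of the kernel of $\det\otimes\det$. The restriction of $M_0$ to
the two special orthogonal groups is projective on each side. By Clifford
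theory its character defines a bijection between the irreducible characters of
their unipotent blocks. It is therefore a Morita equivalence by \cite{Br}.

For type $B$ we use the description on which Theorem \ref{eteve} rests. In
\cite{E} the unipotent blocks are described by an algebra built only from $q$
and from Soergel bimodules for the Weyl group acting on the completed group
algebra of the cocharacter lattice. Over $\BF_\ell$ with $\ell$ odd, these
data are the same for $\SO_{2n+1}$ and $\PCSp_{2n}$. So type $B$ follows from
type $C$.

It remains to see that there are enough primes $r$. Let $q$ and $q'$ generate
the same closed subgroup of $\BZ_\ell^\times$, and let
$m=4(\ell-1)\ell^{n_{q'}}$. The generators of this subgroup form an open
subset of $\BZ_\ell^\times$. By Dirichlet's theorem there is thus a prime
$p>m$ which is such a generator and is congruent to $q$ modulo $\ell^{n_q}$.
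There is then an integer $u>1$, prime to $m$, such that
$p^u\equiv q'\pmod{\ell^{n_{q'}}}$.

Let $2^s$ be the $2$-part of $u-1$, and let $m'$ be the least common multiple
of $m$ and $2^{s+1}$. As $p$ is unramified in $\BQ(\mu_{m'})$, the polynomial
$X^{2^s}-p$ is irreducible over this field. So the automorphism
$\zeta\mapsto\zeta^u$ extends to $\BQ(\mu_{m'},p^{1/2^s})$ fixing $p^{1/2^s}$.
By Chebotarev's theorem there are infinitely many primes $r\equiv u\pmod{m'}$
modulo which $p$ is a $2^s$-th power. For these, $2^s$ is the $2$-part of
$r-1$, so $p$ has odd order modulo $r$. This order exceeds $2n+1$ when $r$ is
large. Also $p^r\equiv q'\pmod{\ell^{n_{q'}}}$.

In the sequence
$$\BG(q),\qquad\BG(p),\qquad\BG(p^r),\qquad\BG(q'),$$
consecutive groups have Morita equivalent unipotent blocks over
$\overline\BF_\ell$. The first and last steps are Theorem \ref{eteve}, and the
middle one is the descent constructed above. This proves Theorem
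\ref{closure}.\qed

\end{document}
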